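# A positive Green function suffices: the fractional Yamabe problem and infinitely many solutions of Yamabe-type equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical equation $Pu=u^{(n+\alpha)/(n-\alpha)}$ on a closed manifold has a positive solution whenever $P$ is a self-adjoint classical pseudodifferential operator with principal symbol $|\xi|^\alpha$ and positive Green function. This solves the fractional Yamabe problem of González and Qing for smooth compactifications, and the Cherrier–Escobar problem with arbitrary potentials. For the Schrödinger equation in dimension at least four, and for the boundary problem, we also prove that there are infinitely many positive solutions as soon as the potential exceeds the conformal one at a single point.

## 1. Introduction

Let $(M^n,g)$ be a closed Riemannian manifold and $0<\alpha<n$. The Yamabe problem, Escobar's Riemann mapping problem, the constant $Q$-curvature problem and the fractional Yamabe problem all lead to
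$$Pu=u^{\frac{n+\alpha}{n-\alpha}},\qquad u>0,\tag{1}$$
where $P$ has principal symbol $|\xi|_g^\alpha$. They have been treated one operator at a time, with test functions adapted to the local geometry.

### Known results

* **Second order.** The Yamabe problem was settled by Aubin and Schoen [Au, Sc]. Bahri and Brezis [BB] conjectured that (1) is solvable for every coercive $-\Delta+h$, and proved it for $n\le5$ or under homological assumptions. H. Chen and L. Ma [CM] recently obtained one solution for every smooth coercive potential.
* **Escobar's problem.** After work of Escobar [Es], Marques, Almaraz and S. Chen, the remaining cases were solved by Mayer and Ndiaye [MN1] with the barycenter technique of Bahri and Coron [BC]. These results concern the conformally covariant operator.
* **GJMS operators** with positive Green function are treated in [HY, MzV, MzN].
* **The fractional Yamabe problem** was posed in [GQ]. It was solved in [GQ, GW, KMW] under local curvature and dimension conditions. It was solved in [MN2] for Poincaré–Einstein manifolds whose infinity is two-dimensional or locally conformally flat. These results leave open, for example, $\gamma<1/2$ with positive mean curvature.
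* **Multiplicity.** On the round sphere with constant $h>n(n-2)/4$ there are infinitely many positive solutions ([CWY] for $n\ge5$, [VW] for $n=4$). These constructions use symmetry. I know of no such result on a general manifold.

### New results

**Theorem A.** *Let $P$ be an invertible self-adjoint classical pseudodifferential operator on $M$ with principal symbol $|\xi|_g^\alpha$, $0<\alpha<n$. If its Green function is positive off the diagonal, then (1) has a smooth solution.*

**Theorem B (fractional Yamabe problem).** *Let $(X^{n+1},g^+)$, $n\ge2$, be a connected asymptotically hyperbolic manifold whose compactified metric is smooth up to the boundary $M$. Let $\gamma\in(0,1)$ and assume $\lambda_1(-\Delta_{g^+})>n^2/4-\gamma^2$. If $\gamma=1/2$, assume that $M$ is minimal in the geodesic compactification, so that the scattering operator has no pole. Then the conformal infinity contains a metric of constant fractional curvature $Q_\gamma$.*

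**Theorem C.** *Let all coefficients be smooth.*

*(i) Let $M^n$ be closed and connected, $n\ge4$, and let $-\Delta+h$ be coercive. If $h>\frac{n-2}{4(n-1)}\mathrm{Scal}$ at one point, then*
$$-\Delta u+hu=u^{\frac{n+2}{n-2}}$$
*has positive solutions $u_j$ with pairwise distinct energies and $\max u_j\to\infty$.*

*(ii) Let $X^{n+1}$, $n\ge2$, be compact and connected with boundary $M$. The problem*
$$-\Delta u+hu=0\ \text{ in }X,\qquad \partial_\nu u+bu=u^{\frac{n+1}{n-1}}\ \text{ on }M$$
*has a positive solution if and only if $\int_X(|\nabla u|^2+hu^2)+\int_Mbu^2$ is coercive. If moreover $b>\frac{n-1}2H$ at one point, it has positive solutions $u_j$ with pairwise distinct energies and $\max u_j\to\infty$. Here $H$ is the mean curvature, equal to $1$ for the unit ball.*

The threshold in (i) is sharp: the solution set is compact when the opposite strict inequality holds everywhere [Dr]. Statement (i) is false for $n=3$ [BL]. The main theorem of [MN1] is the conformal case of (ii).

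The solutions need not be minimizers. I do not treat compactifications with logarithmic terms, or the Bahri–Brezis conjecture for merely bounded potentials.

### Method

We use the dual integral equation, as in [HY]. We define the excess energy $E(a,\mu)$ of an optimally corrected bubble with centre $a$ and size $\mu$. We show that it has an asymptotic expansion up to $O(\mu^{n-\alpha})$. For Theorem A *the coefficients are never computed*, because every outcome gives a solution.

1. If the leading coefficient is negative somewhere, minimization works.
2. If all coefficients vanish, the Bahri–Coron argument works.
3. If the leading coefficient is positive somewhere, there are infinitely many solutions.

No positive mass theorem or conformal normal coordinates are needed.

In case 3 we use cycles of bubbles on the fibres of a map to $\mathbb R^{n-1}$, an equal-mass constraint, and a mod 2 intersection. These devices appear in [CM], where they give one solution for $-\Delta+h$. We use them to trap a Palais–Smale level just above each large power of two. The binary-tree configurations are those of Gromov's waist theorem [Gr].

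## 2. The integral equation

Put
$$s=n-\alpha,\qquad q=\frac{2n}{n+\alpha}\in(1,2),\qquad q'=\frac{2n}s,\qquad r=\frac2q=1+\frac\alpha n .$$
Choose $\kappa$ so that $K_0(x,y)=\kappa|x-y|^{-s}$ satisfies the Hardy–Littlewood–Sobolev (HLS) inequality $\iint K_0ff\le\|f\|_q^2$ on $\mathbb R^n$ with sharp constant $1$. Let $U=c(1+|x|^2)^{-n/q}$ with $\|U\|_q=1$, and call the functions $\lambda^{n/q}U(z+\lambda x)$ *bubbles*. We use three classical facts.

* The bubbles are the nonnegative maximizers of norm one, and $K_0U=U^{q-1}$ [Lb].
* Normalized maximizing sequences are precompact in $L^q$ up to translations and dilations [Ln].
* The bubbles are the only nonzero nonnegative $L^q$ solutions of $K_0f=f^{q-1}$ [CLO, Li].

We allow $M$ to be disconnected, with different components at a fixed large distance. The kernel $K$ on $M$ always satisfies:

**(K1)** $K$ is symmetric, positive and continuous off the diagonal, and $d(x,y)^sK(x,y)\to\kappa$ uniformly as $d(x,y)\to0$.

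Thus $K\asymp d^{-s}$. Set
$$Q(f,f')=\iint Kf f',\qquad Q(f)=Q(f,f),\qquad \mathcal E(f)=\big(\|f\|_q^2/Q(f)\big)^{n/\alpha},$$
and $\mathcal X=\{f\ge0:\|f\|_q=1\}$. We regard $f^q$ as a measure.

A *solution* is a nonzero $0\le f\in L^q$ with $Kf=f^{q-1}$. Its *mass* is $\|f\|_q^q=\mathcal E(f)$.

Solutions are positive and continuous. Indeed, let $u=f^{q-1}$ and $V=u^{q'-2}1_{u>T}$. Then $u-K(Vu)$ is bounded. By HLS, $v\mapsto K(Vv)$ has norm at most $C_t\|V\|_{n/\alpha}$ on $L^t$ for $q'\le t<\infty$. Taking $T$ large gives $u\in L^t$ for every such $t$. Hence $u=K(u^{q'-1})$ is continuous.

**Rescaling.** For an orthonormal frame $e$ at $a\in M$, let $\chi_e$ be the normal chart and $J_e$ its volume density. Define $k_e$ by
$$K(\chi_ex,\chi_ey)\,(J_e(x)J_e(y))^{1/q'}=K_0(x,y)(1+k_e(x,y)),\qquad |x|,|y|<\varrho .$$
By (K1) we can fix $\varrho$ so that $|k_e|\le\eta$, where $\eta=\eta(n,\alpha)$ is chosen in Section 4. Put
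$$R_{e,\mu}f(x)=\mu^{n/q}(J_e^{1/q}f\circ\chi_e)(\mu x),\qquad \varepsilon_{e,\mu}(x,y)=k_e(\mu x,\mu y),$$
both extended by zero. On $L^q(B_\varrho(a))$, the map $R_{e,\mu}$ is an isometry that turns $Q$ into the form with kernel $K_0(1+\varepsilon_{e,\mu})$.

We will use two further conditions.

**(K2)** With $\rho=|x|+|y|$, and uniformly in $e$,
$$k_e=\sum_{1\le j<s}k_{e,j}+k_{e,*}|x-y|^s\log\rho+O(\rho^s).$$
Here $k_{e,j}=O(\rho^j)$ is homogeneous of integer degree $j$. The numbers $k_{e,*}$ are bounded, and vanish unless $s\in\mathbb N$.

**(K3)** $s\ge1$, and $d^sK=\kappa+O(d^t)$ for every $t<1$.

When $s\ge1$, (K2) implies (K3).

**Definition.** Let $N_{a,R}(f)=\|f\|_1+\|f\|_{L^q(M\setminus B_R(a))}$. A nonempty open set $D$ is a *barrier* if
$$\frac{1-Q(f_j)}{N_{a,R}(f_j)^2}\to+\infty$$
whenever $a\in D$, $R>0$, $f_j\in\mathcal X$ and $f_j^q\rightharpoonup\delta_a$.

**Theorem 1.** *Under (K1) and (K2) there is a solution.*

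**Theorem 2.** *Under (K1) and (K3), if there is a barrier, then there are solutions $f_j$ with pairwise distinct masses and $\|f_j\|_\infty\to\infty$.*

## 3. Flow and compactness

On nonzero nonnegative functions put $\mathcal Tf=(\|f\|_q^q\,Kf/Q(f))^{q'-1}$. This map is homogeneous of degree one and locally Lipschitz in $L^q$. For $f\in\mathcal X$ let $\mathcal G(f)=\|\mathcal Tf-f\|_q$.

The flow $\dot f=\mathcal Tf-f$ satisfies $f(t)\ge e^{-t}f(0)$ and
$$\frac d{dt}\log\frac{Q(f)}{\|f\|_q^2}=\frac2{\|f\|_q^q}\int\big((\mathcal Tf)^{q-1}-f^{q-1}\big)(\mathcal Tf-f).$$
By Hölder's inequality the integral is at least $c\|\mathcal Tf-f\|_q^2\,\|\mathcal Tf+f\|_q^{q-2}$. On sublevel sets of $\mathcal E$ we have $\|\mathcal Tf\|_q\le C\|f\|_q$, so the flow is global. After normalization we get a continuous semiflow $\Theta_t$ on $\mathcal X$. On each sublevel set it satisfies
$$\frac d{dt}\mathcal E\le-c\,\mathcal G^2,\qquad \|\dot\Theta\|_q\le2\mathcal G.\tag{2}$$

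Call $c$ a *level* if there are $f_j\in\mathcal X$ with $\mathcal E(f_j)\to c$ and $\mathcal G(f_j)\to0$. By (2), $\inf\mathcal E>0$ is a level, and
$$[c_1,c_2]\text{ contains no level}\ \Longrightarrow\ \Theta_T\{\mathcal E\le c_2\}\subset\{\mathcal E<c_1\}\text{ for some }T.\tag{3}$$

The next lemma is the analogue of Struwe's theorem [St].

**Lemma 3.** *For such a sequence, along a subsequence,*
$$cf_j^q\rightharpoonup f^q+\sum_{i=1}^k\delta_{a_i},$$
*where $k\ge0$ and $f$ is zero or a solution. In particular $c=\|f\|_q^q+k$.*

*Proof.* Call a bounded sequence $h_j\ge0$ in $L^q$ an approximate solution if $Kh_j-h_j^{q-1}\to0$ in $L^{q'}$. The sequence $h_j=\mathcal E(f_j)^{1/q}f_j$ is one. We pass to subsequences freely.

We use a splitting of Brezis–Lieb type. If $h_j\ge0$ is bounded in $L^q$ and $h_j\to h$ a.e., then $h_j'=(h_j-h)_+$ satisfies
$$h_j-h_j'\to h\text{ in }L^q,\qquad h_j^{q-1}-h_j'^{\,q-1}\to h^{q-1}\text{ in }L^{q'},\qquad h_j^q-h_j'^{\,q}\to h^q\text{ in }L^1.\tag{4}$$
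Indeed, these nonnegative differences are bounded by $h$, $h^{q-1}$ and $qh_j^{q-1}h$, so Vitali's theorem applies.

Let $h_j\rightharpoonup f$. Since $K:L^q\to L^1$ is compact, $h_j\to(Kf)^{q'-1}$ a.e. Hence $Kf=f^{q-1}$. By (4), $(h_j-f)_+$ is an approximate solution, and it tends to $0$ in $L^1$.

Now let $h_j$ be an approximate solution tending to $0$ in $L^1$, with $\|h_j\|_q\ge c>0$. Put $\|h\|_*=\sup_{a,R}R^{-s/2}\int_{B_R(a)}h$. Summing over dyadic annuli, as in Hedberg's inequality, gives
$$Kh\le C\big(R^\alpha\mathcal Mh+R^{-s/2}\|h\|_*\big)\qquad\text{for all }R>0,$$
where $\mathcal M$ is the maximal function. Optimizing in $R$ gives $\|Kh\|_{q'}\le C\|h\|_q^{q-1}\|h\|_*^{2-q}$. So there are balls with $\int_{B_{\mu_j}(a_j)}h_j\ge c\mu_j^{s/2}$. Necessarily $\mu_j\to0$, and we may assume $a_j\to a$.

The functions $\tilde h_j=R_{e_j,\mu_j}h_j$ have a nonzero weak limit $h$. The rescaled potentials converge to $K_0h$ in $L^1_{\rm loc}$, because the region $|y|>L$ contributes $O(L^{-s/2})$ and compactness applies on $|y|\le L$. As before, $\tilde h_j\to h$ a.e. and $K_0h=h^{q-1}$. Thus $h$ is a bubble.

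Replace $\tilde h_j$ by $(\tilde h_j-h)_+$, leaving $h_j$ unchanged outside the chart. By (4) and (K1), the result is an approximate solution, and its limit measure is smaller by $\delta_a$. Each step removes mass one, so the process stops. ∎

**Lemma 4.** *If $f_j\in\mathcal X$, $\|f_j\|_1\to0$ and $f_j^q\rightharpoonup\mathfrak m$, then $\limsup Q(f_j)\le\sum_x\mathfrak m(\{x\})^r$.*

*Proof.* Partition $M$ into small sets $A_i$ with $\mathfrak m(\partial A_i)=0$. The cross terms tend to zero: use HLS near the boundaries, and $\|f_j\|_1\to0$ away from them. By (K1) and the sharp inequality, the diagonal terms contribute at most $(1+o(1))\sum\mathfrak m(A_i)^r$, where $o(1)$ refers to the mesh. Let the mesh tend to zero and use $r>1$. ∎

## 4. One bubble

### The corrected bubble

Stereographic projection identifies $d\sigma=U^qdx$ with the normalized round measure on $S^n$. The probability measure $d\nu=K_0(x,y)U(x)U(y)\,dx\,dy$ has both marginals equal to $\sigma$. Through Lemma 6, norms refer to $\sigma$ or $\nu$. Note that
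$$\Lambda=1+|x|+|y|\ \in L^t(\nu)\qquad\text{for all }t<n.$$

The conditional expectation
$$\mathsf A\phi(x)=U(x)^{1-q}\int K_0(x,y)\phi(x,y)U(y)\,dy$$
is a contraction on every $L^t$. Under $\mathsf A$, functions of one variable are evaluated at $y$. On such functions $\mathsf A$ is the compact operator with kernel $c|\xi-\xi'|^{-s}$ on $S^n$. By the Funk–Hecke formula, its eigenvalue on spherical harmonics of degree $l$ is
$$\lambda_l=\prod_{0\le i<l}\frac{i+s/2}{i+n-s/2},\qquad\text{so}\qquad 1=\lambda_0>\lambda_1=q-1>\lambda_2>\dots>0.$$
Let $\mathcal H$ be the harmonics of degree one and $\Pi$ the projection onto $\mathcal H^\perp$. By the Fredholm alternative, duality and interpolation, $\Gamma=(q-1-\mathsf A)^{-1}\Pi$ is bounded on $L^t$, uniformly for $1\le t\le\infty$.

Let $\varepsilon=\varepsilon_{e,\mu}$ and
$$\mathcal F(w)=\Gamma\big[\mathsf A(\varepsilon(1+w))-(1+w)^{q-1}+1+(q-1)w\big].$$
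For small $\eta$, $\mathcal F$ preserves a ball $\|w\|_\infty\le C\eta$, on which
$$\|\mathcal Fw-\mathcal Fw'\|_t\le C\big\|(|\varepsilon|+|w|+|w'|)(w-w')\big\|_t .\tag{5}$$
So $\mathcal F$ is a contraction for all these norms. Its fixed point $w$ and the iterates $w_m=\mathcal F^m(0)$ have $L^t$ norm at most $C\|\varepsilon\|_t$. The function $F=1+w$ satisfies
$$F\perp\mathcal H,\qquad F^{q-1}-\mathsf A((1+\varepsilon)F)\in\mathcal H.\tag{6}$$

Write $Q_\varepsilon(v)=\int(1+\varepsilon)v(x)v(y)\,d\nu$. Testing (6) with $F$ gives $Q_\varepsilon(F)=\int F^qd\sigma$. Define
$$E(a,\mu)=\int F^q\,d\sigma-1 .$$
By uniqueness of $w$, this does not depend on the frame. It is continuous, because $w$ depends continuously on $\varepsilon$ in $L^1$. Integrating (6) gives $(q-2)\int w=\int\varepsilon+O(\|\varepsilon\|_2^2)$. Hence
$$E=-\frac n\alpha\int\varepsilon\,d\nu+O(\|\varepsilon\|_2^2).\tag{7}$$

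Let $\varphi_{a,\mu}\in\mathcal X$ be supported in $B_\varrho(a)$, with rescaling proportional to $FU$ on $\{|x|<\varrho/\mu\}$. It depends continuously on $(a,\mu)$, and $\varphi_{a,\mu}^q\rightharpoonup\delta_a$ uniformly as $\mu\to0$. The discarded region has $\sigma$-measure $O(\mu^n)$, so
$$\mathcal E(\varphi_{a,\mu})=1+E(a,\mu)+O(\mu^n).\tag{8}$$
Also $\varphi_{a,\mu}\le C\mu^{-n/q}$ everywhere, and $\varphi_{a,\mu}\ge c\mu^{-n/q}$ on $B_\mu(a)$.

### The expansion

**Lemma 5.** *Under (K2) there are bounded functions $c_j,c_*$ such that, uniformly in $a$,*
$$E(a,\mu)=\sum_{1\le j<s}c_j(a)\mu^j+c_*(a)\mu^s\log\frac1\mu+O(\mu^s).$$

*Proof.* Write $\phi=\mathcal O(t)$ if $\|\phi\|_\beta\le C_\beta\mu^t$ for all $1\le\beta<n/t$, uniformly in $e$. By Hölder's inequality, $\mathcal O(t)\mathcal O(t')=\mathcal O(t+t')$.

Call a uniformly bounded family $\phi=\phi_{e,\mu}$ *expandable* if there are functions $\phi_j,\phi_*$, independent of $\mu$, with $\mu^j\phi_j=\mathcal O(j)$, $\mu^s\phi_*=\mathcal O(s)$ and
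$$\phi-\sum_{1\le j<t}\mu^j\phi_j=\mathcal O(t)\quad(0<t<s),\qquad \phi-\sum_{1\le j<s}\mu^j\phi_j-\mu^s(\log\mu)\phi_*=\mathcal O(s).$$

By (K2), $\varepsilon$ is expandable, with remainders bounded by $C(\mu\Lambda)^t$ and $C(\mu\Lambda)^s\log(2\Lambda)$. Outside the rescaled chart these bounds hold because $\mu\Lambda\ge\varrho$.

The class is preserved by $\mathsf A$ and $\Gamma$. It is also closed under products. To see this, write
$$\phi\psi=\Big(\phi-\sum_{j<t}\mu^j\phi_j\Big)\psi+\sum_{j<t}\mu^j\phi_j\psi ,$$
and expand $\psi$ to order $t-j$ in the $j$th summand. For $t=s$ there is an extra term $\mu^s(\log\mu)\phi_*\psi$. It is $\mathcal O(s)$, because $\psi=\mathcal O(t')$ for all small $t'>0$.

Fix an integer $m>s+1$. An expandable $\phi$ is $\mathcal O(t/m)$ for every $t\le s$, so $\phi^m=\mathcal O(t)$. By Taylor's formula, the class is closed under composition with smooth functions vanishing at $0$. Hence every $w_i$ and every $(1+w_i)^q-1$ is expandable.

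Finally, (5), Hölder's inequality and induction give $\|w-w_{i-1}\|_t\le C_i\|\varepsilon\|_{it}^i$. Thus $\|w-w_{m-1}\|_1=O(\mu^s)$, and
$$E=\int\big((1+w_{m-1})^q-1\big)d\sigma+O(\mu^s).\qquad∎$$

### Stability and barriers

Put $\mathsf d(v)=\int\min(v^2,|v|^q)\,d\sigma$. The next lemma is a dual estimate of Bianchi–Egnell type [BE].

**Lemma 6.** *Let $\eta$ be small. If $v\perp\mathcal H$, $\int F^{q-1}v\,d\sigma=0$, $F+v\ge0$ and $\|v\|_q$ is small, then*
$$Q_\varepsilon(F+v)\le(1+E)^{1-r}\big(1-c\,\mathsf d(v)\big)\|F+v\|_q^2 .$$

*Proof.* Put $m=1+E$. By (6), $Q_\varepsilon(F+v)=m+Q_\varepsilon(v)$. Let
$$B=\frac2q\int\big((F+v)^q-F^q-qF^{q-1}v\big)d\sigma .$$
Convexity of $t^r$ gives $\|F+v\|_q^2\ge m^{r-1}(m+B)$. So it suffices to prove $B-Q_\varepsilon(v)\ge c\,\mathsf d(v)$.

For small $\theta$, split $v=v_1+v_2$ with $v_1=v1_{|v|\le\theta}$. Taylor's formula and strict convexity give
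$$B\ge(q-1-C\theta-C\eta)\|v_1\|_2^2+c_\theta\|v_2\|_q^q .$$
Let $\mathsf A'$ be the part of $\mathsf A$ acting on degrees $\ge2$. It is bounded from $L^q$ to $L^{q'}$, and has norm $\lambda_2$ on $L^2$. Since $|\int v|=|\int(1-F^{q-1})v|\le C\eta\|v\|_q$,
$$Q_\varepsilon(v)\le\langle\mathsf A'v,v\rangle+C\eta\|v\|_q^2\le(\lambda_2+\theta+C\eta)\|v_1\|_2^2+C_\theta\|v_2\|_q^2 .$$
As $\lambda_2<q-1$, we can fix $\theta$ and $\eta$ so that the $v_1$ terms leave a positive multiple of $\|v_1\|_2^2$. As $q<2$, the last term is absorbed when $\|v\|_q$ is small. ∎

**Lemma 7.** *If $E(a,\mu)/\mu^s\to+\infty$ uniformly on a nonempty open set $D$, then $D$ is a barrier.*

*Proof.* Let $f_j^q\rightharpoonup\delta_a$ with $a\in D$. We may assume $R<\varrho/2$. Write $N_j=N_{a,R}(f_j)$; then $N_j\to0$. By Lemma 4 it suffices to treat subsequences with $Q(f_j)\to1$.

In a chart at $a$, such a sequence is maximizing for the Euclidean inequality. So $R_{\bar e_j,\bar\mu_j}f_j\to U$ in $L^q$, for suitable frames $\bar e_j$ at points $\bar a_j\to a$ and scales $\bar\mu_j\to0$.

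Move the centre to $\chi_{\bar e_j}(\bar\mu_jz)$, transporting the frame, and change the scale to $\lambda\bar\mu_j$. The rescaled functions converge to $\lambda^{n/q}U(z+\lambda x)$, uniformly for $(z,\lambda)$ near $(0,1)$. At $(0,1)$ the parameter derivatives of this family, divided by $U$, form a basis of $\mathcal H$. By Brouwer degree we can therefore choose centres $a_j\to a$ and scales $\mu_j\to0$ such that $U^{-1}R_{e_j,\mu_j}f_j$ is orthogonal to $\mathcal H$ and tends to $1$ in $L^q(\sigma)$. Thus
$$R_{e_j,\mu_j}f_j=t_j(F_j+v_j)U,\qquad t_j\to1,$$
where $v_j\to0$ satisfies the hypotheses of Lemma 6.

Let $h_j=f_j1_{M\setminus B_\varrho(a_j)}$ and
$$Y_j=E(a_j,\mu_j)+\mathsf d(v_j)+\|h_j\|_q^q.$$
Since $\|f_j-h_j\|_q^2\le1-\|h_j\|_q^q$, Lemma 6 gives $Q(f_j-h_j)\le1-cY_j$. Splitting $f_j$ at $\partial B_R(a)$ gives $Q(f_j,h_j)\le CN_j^2$. Hence
$$1-Q(f_j)\ge cY_j-CN_j^2 .$$

It remains to show $N_j^2=o(Y_j)$. The term $F_jU$ contributes $O(\mu_j^{s/2})$ to $N_j$, and $h_j$ contributes $O(\|h_j\|_q)$. Both are $o(Y_j^{1/2})$.

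Let $\hat v_j$ be the function on $B_\varrho(a_j)$ whose rescaling is $v_jU$. Splitting at $|v_j|=1$ shows that, for any set $A$,
$$\|v_j1_A\|_{L^q(\sigma)}\le\sigma(A)^{1/q-1/2}\mathsf d(v_j)^{1/2}+\mathsf d(v_j)^{1/q}.$$
So $\|\hat v_j\|_q=O(Y_j^{1/2})$, and the $L^q$ norm of $\hat v_j$ outside any fixed ball about $a$ is $o(Y_j^{1/2})$. Hölder's inequality on small balls then gives $\|\hat v_j\|_1=o(Y_j^{1/2})$. ∎

## 5. Several bubbles

Let $\mathcal B_p$ be the compact space of probability measures on $M$ supported on at most $p$ points. Define the continuous map
$$\Phi_\mu:\mathcal B_p\to\mathcal X,\qquad \Phi_\mu\Big(\sum t_i\delta_{a_i}\Big)=\Big(\sum t_i\varphi_{a_i,\mu}^q\Big)^{1/q}.$$
Put $\bar E(\mu)=\sup_a|E(a,\mu)|+\mu^n$, which tends to $0$ with $\mu$.

**Lemma 8.** *The following hold for small $\mu$, with constants independent of $p$.*

*(a) $\mathcal E\big((\sum f_i^q)^{1/q}\big)\le\sum\mathcal E(f_i)$ for nonzero $f_i\ge0$. For $\tau=\sum t_i\delta_{a_i}\in\mathcal B_p$,*
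$$\mathcal E(\Phi_\mu\tau)\le(1+C\bar E)\Big(\sum t_i^r\Big)^{-n/\alpha}\le p(1+C\bar E).$$

*(b) If $\tau$ is supported in $\{a,a'\}$, then*
$$\mathcal E(\Phi_\mu\tau)\le2+C\bar E-c\Big(\frac\mu{\mu+d(a,a')}\Big)^s.$$

*(c) If $\bar E=O(\mu^s)$, there is $N$ such that $\max_{\mathcal B_N}\mathcal E\circ\Phi_\mu<N$ for all sufficiently small $\mu$.*

*Proof.* By Hölder's inequality, if $f\in\mathcal X$ and $\sum t_i=1$, then
$$Q(f)\ge\sum A_it_i^r\quad\Longrightarrow\quad\mathcal E(f)\le\sum A_i^{-n/\alpha}.\tag{9}$$
For an index set $I$ let $f_I=(\sum_{I}f_i^q)^{1/q}$ and
$$\mathcal D_I(x,y)=f_I(x)f_I(y)-\sum_If_i(x)f_i(y).$$
The $\ell^q$ norm dominates the $\ell^2$ norm. By Cauchy–Schwarz, $\mathcal D_I$ is therefore nonnegative and increasing in $I$. Together with (8) and (9), this proves (a).

Now let $f_i=t_i^{1/q}\varphi_{a_i,\mu}$. We claim that
$$\mathcal D_{\{i,j\}}\ge c\min(t_i,t_j)^r\mu^{-2n/q}\qquad\text{on }B_\mu(a_i)\times B_\mu(a_j).\tag{10}$$
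Put $Z=f_{\{i,j\}}(x)f_{\{i,j\}}(y)$ and $Z_j=f_j(x)f_j(y)\le Z$. The arithmetic–geometric mean inequality gives
$$t_j\partial_{t_j}Z\ge rZ^{1-q/2}Z_j^{q/2}\ge rZ_j=t_j\partial_{t_j}Z_j .$$
So $\mathcal D_{\{i,j\}}$ increases with each weight, and we may assume $t_i=t_j$. After scaling, (10) becomes a lower bound for $|u|_q|v|_q-u\cdot v$ on the compact set
$$\{u,v\in[0,C]^2:\ u_1\ge c,\ v_2\ge c\}.$$
This function is positive there: either one vector has two nonzero entries, or $u\cdot v=0$. This proves (10).

Integrating (10) against $K$ gives a gain in $Q$ of
$$c\min(t_i,t_j)^r\Big(\frac{\mu}{\mu+d(a_i,a_j)}\Big)^s.$$
With (9), this proves (b).

For (c), suppose first that two of the balls $B_\mu(a_i)$ meet. Then (a) and (b) give $\mathcal E\le N-c+CN\mu^s$. Otherwise the gains of all pairs add. Order the weights decreasingly and apply (9) with $A_i=1-C\mu^s+c(i-1)\mu^s$. This gives
$$\mathcal E\le N-\frac n\alpha\Big(c\,\frac{N(N-1)}2-CN\Big)\mu^s+O_N(\mu^{2s}).$$
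Take $N$ large and then $\mu$ small. ∎

## 6. Proof of Theorem 2

By (K3), $n\ge2$. We show that for every large $p=2^k$ there is a level in $(p,p+\epsilon_p]$, where $\epsilon_p\to0$.

### Step 1. Bubbles on a fibre

Take a smooth triangulation of $M$ and send its vertices to points of $\mathbb R^{n-1}$ in general position. The piecewise affine extension $\pi:M\to\mathbb R^{n-1}$ has rank $n-1$ on each $n$-simplex. Each fibre lies in a bounded number of curves of bounded length. For large $p$, a fibre is therefore covered by $p/2$ sets of diameter at most $C/p$. So any $p$ points of a fibre contain $p/4$ disjoint pairs at distance at most $C/p$.

Fix $t$ with $s/(s+1)<t<1$. By (K3), $|\varepsilon|\le C(\mu\Lambda)^t$, so $\bar E\le C\mu^t$ by (7). Put
$$\mu_1=p^{-1-1/s},\qquad\epsilon_p=Cp\mu_1^t\to0 .$$
Lemma 8(a) gives
$$\mathcal E\circ\Phi_\mu\le j+\epsilon_p\quad\text{on }\mathcal B_j,\qquad j\le p,\quad\mu\le\mu_1.\tag{11}$$
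At $\mu=\mu_1$, each close pair gains $c/p$ by Lemma 8(b). So for large $p$,
$$\mathcal E(\Phi_{\mu_1}\tau)\le p+\epsilon_p-c/4<p\qquad\text{if }\tau\in\mathcal B_p\text{ is supported in a fibre.}\tag{12}$$
Fix such a $p=2^k$ with $\epsilon_p<1$.

### Step 2. A family of configurations

Choose coordinates on an open subset of the barrier $D$, inside one simplex, with $\pi(x)=(x_1,\dots,x_{n-1})$. After an affine change of the target, we may assume that the chart contains the closed unit ball.

Index $p$ points by the words $i\in\{\pm1\}^k$. To each of the $p-1$ words $\omega$ of length less than $k$, attach a vector $v_\omega\in S^{n-1}$. Set
$$z_i=\sum_{j=1}^k4^{-j}\,i_j\,v_{i_1\dots i_{j-1}} .$$
These points are distinct. The average of the $z_i$ over words beginning with $(\omega,+)$, minus the average over words beginning with $(\omega,-)$, is a fixed positive multiple of $v_\omega$.

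So the configurations $z=(z_i)$ form a manifold $\Sigma\cong(S^{n-1})^{p-1}$. The automorphism group $G$ of the binary tree has order $2^{p-1}$. It acts freely on $\Sigma$ by permuting the points.

Fix $R>0$ so that, for every $z\in\Sigma$, the coordinate balls $B(z_i,2R)$ are disjoint and lie in the chart. Fix a continuous $0\le\psi\le1$, equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$. For a probability measure $\mathfrak m$ and $z\in\Sigma$, put
$$m_i=\int\psi(x-z_i)\,d\mathfrak m,\qquad y_i=\int\psi(x-z_i)(x-z_i)\,d\mathfrak m,\qquad \ell=\int\min_id(x,z_i)\,d\mathfrak m .$$
Call $(\mathfrak m,z)$ *balanced* if all $m_i$ are equal and all $y_i$ vanish.

### Step 3. The energy of balanced functions

*Claim. There are $\ell_0,\delta>0$ such that, for $f\in\mathcal X$ with $(f^q,z)$ balanced,*
$$\ell\le\ell_0\ \Rightarrow\ \mathcal E(f)>p,\qquad\qquad \ell=\ell_0\ \Rightarrow\ \mathcal E(f)>p+2\delta.\tag{13}$$

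We first show that, for small $\ell$,
$$Q(f)\le p^{1-r}-\|f\|_1^2.\tag{14}$$
Consider a balanced sequence with $\ell\to0$ and $z\to z^\infty$. Each ball $B(z_i,R)$ has mass at most $1/p$. So we can partition $M$ into sets $\Omega_i\supset B(z_i,R)$ of mass exactly $1/p$. Let $f_i=f1_{\Omega_i}$ and $N_i=N_{z_i^\infty,R'}(f_i)$, with $R'$ small and fixed.

For $i\ne j$ we have $Q(f_i,f_j)\le CN_iN_j$. This follows from HLS and the fact that $B_{R'}(z_i^\infty)$ stays away from $\Omega_j$. Also $pf_i^q\rightharpoonup\delta_{z_i^\infty}$. The barrier property therefore gives $Q(f_i)\le p^{-r}-TN_i^2$ with $T\to\infty$. Summing proves (14).

Choose $\ell_0$ so that, when $\ell\le\ell_0$, (14) holds and the mass outside $\bigcup B(z_i,R)$ is less than $1/p$. This gives the first implication in (13).

Suppose the second fails for every $\delta$. Then there is a balanced sequence with $\ell=\ell_0$ and $Q(f)\to p^{1-r}$. By (14), $\|f\|_1\to0$. A limit $(\mathfrak m,z)$ is balanced, has $\ell=\ell_0$, and has no atom heavier than $1/p$.

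Lemma 4 gives $\sum\mathfrak m(\{x\})^r\ge p^{1-r}$. So $\mathfrak m$ consists of $p$ atoms of mass $1/p$, one in each $B(z_i,R)$. Since $y_i=0$, these atoms are the $z_i$. Then $\ell=0$, a contradiction. The claim is proved, and we may assume $2\delta<\epsilon_p$.

### Step 4. A mod 2 count

Suppose that $(p,p+\epsilon_p]$ contains no level. Apply (3) to $[p+\delta,p+\epsilon_p]$. Run the flow for a time depending continuously on the initial energy: time $0$ below $p+\delta$, and time $T$ above $p+2\delta$. This turns $\Phi_\mu$ into a continuous family $H_\mu$, $0<\mu\le\mu_1$, with
$$\mathcal E(H_\mu\tau)\le\min\{\mathcal E(\Phi_\mu\tau),\,p+2\delta\}.\tag{15}$$
For small $\mu$ we have $H_\mu=\Phi_\mu$. Hence $\mathfrak m_\mu(\tau)=(H_\mu\tau)^q$ extends continuously to $\mu=0$ by $\mathfrak m_0(\tau)=\tau$.

On the manifold $\mathcal N=(\mathcal B_p\setminus\mathcal B_{p-1})\times\Sigma/G$, consider
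$$S_\mu(\tau,z)=\Big([\pi(a)]_{a\in\operatorname{supp}\tau},\ [m_i]_i,\ (y_i)_i\Big).$$
Here $m_i,y_i$ are computed from $(\mathfrak m_\mu(\tau),z)$, and brackets denote tuples modulo constant tuples. This is a continuous section of a vector bundle of rank
$$(n-1)(p-1)+(p-1)+np=\dim\mathcal N.$$
It vanishes exactly when $\tau$ lies in a fibre and $(\mathfrak m_\mu(\tau),z)$ is balanced. Let $\mathcal Z\subset\mathcal N\times[0,\mu_1]$ be its zero set within the open set $\{\ell<\ell_0\}$.

*The set $\mathcal Z$ is compact.* Take a limit point in $\mathcal B_p\times\Sigma/G\times[0,\mu_1]$. It is balanced and has $\ell\le\ell_0$.

* If $\mu>0$, then (11), (13) and (15) exclude both $\tau\in\mathcal B_{p-1}$ and $\ell=\ell_0$.
* If $\mu=0$, all $m_i$ are positive, so each $B(z_i,2R)$ contains exactly one atom of $\tau$. Balance forces $\tau=\frac1p\sum\delta_{z_i}$ and $\ell=0$.

In both cases the point lies in $\mathcal Z$.

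*There is no zero at $\mu=\mu_1$.* This follows from (12), (13) and (15).

*There is exactly one zero at $\mu=0$, and it is nondegenerate.* At such a zero, $\tau=\frac1p\sum\delta_{z_i}$ and all $\pi(z_i)$ agree. By the averaging formula in Step 2, this means that every $v_\omega$ is a pole $(0,\dots,0,\pm1)$. These $2^{p-1}$ configurations form one $G$-orbit.

Near this zero, write $\tau=\sum t_i\delta_{a_i}$. Then
$$S_0=\big([\pi(a_i)],\ [t_i],\ t_i(a_i-z_i)\big).$$
A vector in the kernel of the differential has $\dot t=0$, $\dot a=\dot z$ and $\pi(\dot v_\omega)=0$. Since $\dot v_\omega$ is tangent to the sphere at a pole, the vector is zero.

These three facts contradict the homotopy invariance of the mod 2 number of zeros. So $(p,p+\epsilon_p]$ contains a level.

### Step 5. Conclusion

By Lemma 3 there is a solution $f_p$ whose mass has fractional part in $(0,\epsilon_p]$. Since $\epsilon_p\to0$, each mass occurs for only finitely many $p$.

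Suppose a subsequence is bounded in $L^\infty$. Since $K:L^\infty\to C(M)$ is compact, a further subsequence converges uniformly to a solution $f$. The limit is nonzero because all masses are at least $\inf\mathcal E$.

Near $f$, the map $f\mapsto f^{q-1}-Kf$ is real analytic and Fredholm on $C(M)$. By Lyapunov–Schmidt reduction, its zero set is locally a finite-dimensional real analytic set. Such a set is locally connected by piecewise smooth arcs. Along an arc of solutions,
$$\tfrac1q\|f\|_q^q-\tfrac12Q(f)=\big(\tfrac1q-\tfrac12\big)\|f\|_q^q$$
is constant, because solutions are critical points of the left side. So the masses in the subsequence are eventually equal, a contradiction. ∎

## 7. Proof of Theorem 1

Suppose some coefficient in Lemma 5 is not identically zero, and take the first such. It is continuous, being the uniform limit of $E(\cdot,\mu)$ divided by the corresponding function of $\mu$. Also $s\ge1$, since for $s<1$ formula (7) gives $E=O(\mu^s)$.

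If this coefficient is negative somewhere, then $\inf\mathcal E<1$ by (8), and Lemma 3 gives a solution. If it is positive somewhere, Lemma 7 gives a barrier, and Theorem 2 applies.

It remains to treat the case $\bar E=O(\mu^s)$. We give a version of the argument of [BC]. Assume there is no solution, so that all levels are positive integers. Take $N$ from Lemma 8(c). Homology has coefficients in $\mathbb Z_2$.

**Topological preliminaries.** The space $\mathcal B_k^\circ=\mathcal B_k\setminus\mathcal B_{k-1}$ is a manifold of dimension $d_k=k(n+1)-1$. Let $\mathcal S_k=\{\frac1k\sum_{i=1}^k\delta_{a_i}\}$, the $k$th symmetric product of $M$.

The spaces $\mathcal B_k$, $\mathcal B_{k-1}$ and $\mathcal S_k$ can be triangulated compatibly. Indeed, after realizing $M$ as a polyhedron, moments of degree at most $2k$ embed them as semialgebraic sets. Since $d_{k-1}\le d_k-2$, there is a fundamental class $[\mathcal B_k]\in H_{d_k}(\mathcal B_k)$.

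Fix $x_0\in M$. The set $Z=\{\tau\in\mathcal B_k^\circ:x_0\in\operatorname{supp}\tau\}$ is a closed submanifold of codimension $n$. Let $\mathrm{eq}:\mathcal B_k^\circ\to\mathcal S_k$ replace all weights by $1/k$. We construct $o_k\in H^n(\mathcal S_k)$ such that $\mathrm{eq}^*o_k$ is Poincaré dual to $Z$.

Collapse the complement of a ball about $x_0$. This gives a map $M\to S^n=\mathbb R^n\cup\{\infty\}$ with $x_0\mapsto0$, and hence a map $\mathcal S_k\to SP^\infty S^n$ (with base point $\infty$). By the Dold–Thom theorem, $SP^\infty S^n=K(\mathbb Z,n)$. The open subset $SP^\infty(S^n\setminus0)$ is contractible. So the generator of $H^n(S^n,S^n\setminus0)$ extends to the pair $(SP^\infty S^n,SP^\infty(S^n\setminus0))$. Its pullback to $(\mathcal B_k^\circ,\mathcal B_k^\circ\setminus Z)$ is nonzero on each normal disc, so it is the Thom class. Let $o_k$ be its pullback to $\mathcal S_k$.

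Give the probability measures the Kantorovich metric. Since $\mathcal S_k$ is a compact polyhedron, $o_k$ extends to an $\epsilon$-neighbourhood $\mathcal V_k$ of $\mathcal S_k$. Put
$$\mathcal U_k=\{f\in\mathcal X:f^q\in\mathcal V_k\},\qquad W_k=\{\mathcal E<k+\delta\},\qquad L_k=\{\mathcal E<k-\delta\}.$$

**Choice of constants.** Suppose $f\in W_k$ and $\Theta_1f\notin L_k$. By (2), the path $\Theta_{[0,1]}f$ has length $O(\sqrt\delta)$ and contains a point with $\mathcal G=O(\sqrt\delta)$. By Lemma 3, this path lies in $\mathcal U_k$ when $\delta$ is small.

Taking first $\delta$ and then $\mu$ small, we also have, for all $k\le N$:

* $\Phi_\mu(\mathcal B_k)\subset W_k$, and $\max_{\mathcal B_N}\mathcal E\circ\Phi_\mu<N$.
* If $\tau\in\mathcal B_k$ and $\Phi_\mu\tau\notin L_k$, then $\tau\in\mathcal B_k^\circ$ and $(\Phi_\mu\tau)^q$ is within $\epsilon$ of $\mathrm{eq}(\tau)$.

The second point holds because Lemma 8(a) forces the weights to be close to $1/k$.

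**Descent.** Let $(V_k)$ be the statement
$$(\Phi_\mu)_*[\mathcal B_k]=0\quad\text{in }H_*(W_k,L_k).$$
By (3), $(V_N)$ holds. We show that $(V_k)$ implies $(V_{k-1})$, and that $(V_1)$ is false.

Assume $(V_k)$. Let $\Psi=\Theta_1\Phi_\mu$ and $C=\mathcal B_k\setminus\Psi^{-1}(L_k)$, a compact subset of $\mathcal B_k^\circ$. On an open neighbourhood $O\subset\mathcal B_k^\circ$ of $C$, the map $\tau\mapsto(\Psi\tau)^q$ is homotopic to $\mathrm{eq}$ within $\mathcal V_k$: follow the flow line back, and then a straight segment. So $\Psi^*o_k=\mathrm{eq}^*o_k$ on $O$.

The map $\Theta_1$ sends $(W_k,L_k)$ into $(\mathcal U_k\cup L_k,L_k)$. By $(V_k)$ and excision, $\Psi$ sends the fundamental class of $(O,O\setminus C)$ to zero in $H_*(\mathcal U_k,\mathcal U_k\cap L_k)$. Take the cap product with $o_k$. It follows that $\Psi$ sends the fundamental class of $(Z,Z\setminus C)$ to zero in $H_*(\mathcal X,L_k)$.

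For $k=1$ this is impossible, because $Z$ is a point and $L_1=\emptyset$.

For $k\ge2$, map the cone over $\mathcal B_{k-1}$ to $\mathcal B_k$ by $(t,\tau)\mapsto t\delta_{x_0}+(1-t)\tau$. This restricts to a homeomorphism from the preimage of $\mathcal B_k^\circ$ onto $Z$. So the cone and $Z$ represent the same class in $H_*(\mathcal B_k,\mathcal B_k\setminus C)$. Taking the boundary gives
$$\Psi_*[\mathcal B_{k-1}]=0\quad\text{in }H_*(L_k).$$
By (3), some $\Theta_T$ maps $L_k$ into $W_{k-1}$. On $\mathcal B_{k-1}$, the maps $\Theta_T\Psi$ and $\Phi_\mu$ are homotopic in $W_{k-1}$. This proves $(V_{k-1})$.

Descending from $N$ to $1$ gives a contradiction. ∎

## 8. Proofs of Theorems A, B and C

### Theorem A

The operator $P^{-1}$ is classical of order $-\alpha$. In normal coordinates, uniformly in the frame, its kernel has the standard expansion [HW, Ch. 7]
$$G(x,y)=\sum_{0\le j<s}G_j(x,x-y)+G_*(x)\log|x-y|+O(1).$$
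Here $G_j(x,z)$ is smooth for $z\neq0$ and homogeneous of degree $j-s$ in $z$. We have $G_0=c|z|_{g(x)}^{-s}$ with $c>0$. The function $G_*$ is smooth, and vanishes unless $s\in\mathbb N$.

Multiply by $|x-y|^s(J_e(x)J_e(y))^{1/q'}$ and Taylor expand the smooth coefficients at $0$. Since $|x-y|^s\log(|x-y|/\rho)=O(\rho^s)$, a constant multiple $K$ of $G$ satisfies (K1) and (K2).

If $f$ is the solution from Theorem 1, a multiple of $f^{q-1}$ solves (1). It is positive and continuous, hence smooth by elliptic regularity. ∎

### A criterion for positivity

Suppose that a real self-adjoint $P$ with principal symbol $|\xi|^\alpha$ satisfies
$$u\in C^\infty(M),\quad u\ge0,\quad u\not\equiv0,\quad u(x_0)=0\quad\Longrightarrow\quad Pu(x_0)<0.\tag{MP}$$
*If $P$ is also positive definite, its Green function is positive.*

To see this, let $\phi>0$ be smooth and $u_\lambda=(P+\lambda)^{-1}\phi$. Then $\lambda u_\lambda\to\phi$ uniformly as $\lambda\to\infty$. By (MP), $\min u_\lambda\neq0$ for every $\lambda\ge0$. By continuity $u_0>0$, so $G\ge0$.

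Suppose $G(x_0,y)=0$ with $x_0\ne y$. Let $\chi$ be a cutoff with small support, equal to $1$ near $y$. By (MP), $P((1-\chi)G(\cdot,y))(x_0)<0$. Also $P(\chi G(\cdot,y))(x_0)\le0$, because (MP) makes the kernel of $P$ nonpositive off the diagonal. This contradicts $PG(\cdot,y)=0$ at $x_0$.

### Theorem B

Let $\rho$ now be a geodesic defining function, $\zeta=n/2+\gamma$, and $\mathcal L=-\Delta_{g^+}-\zeta(n-\zeta)$. We recall the following from [JS, GZ, CG]. Each $u\in C^\infty(M)$ extends to a solution of $\mathcal Lv=0$ with
$$v=\rho^{n-\zeta}\big(u+c\rho Hu+O(\rho^2)\big)-c_\gamma\rho^\zeta\big(P_\gamma u+O(\rho)\big),\qquad c_\gamma>0 .$$
The operator $P_\gamma$ is self-adjoint and classical, with principal symbol $|\xi|^{2\gamma}$. The metric $u^{4/(n-2\gamma)}g$ has constant $Q_\gamma$ exactly when $P_\gamma u$ is a constant multiple of $u^{(n+2\gamma)/(n-2\gamma)}$.

We check (MP); compare [GQ]. By the spectral assumption, a supersolution of $\mathcal L$ whose negative part has compact support is nonnegative. Let $v_1$ be the extension of $1$. Applying this to $v+\epsilon v_1$ and letting $\epsilon\to0$ gives $v\ge0$. Hence $v>0$ by the strong maximum principle.

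Since
$$\mathcal L\rho^t=\big(t(n-t)-\zeta(n-\zeta)\big)\rho^t+O(\rho^{t+1}),$$
the function $\underline v=\rho^\zeta+\rho^{\zeta+1/2}$ is a subsolution on a collar. Choose $c'>0$ with $v>c'\underline v$ on the inner boundary of the collar. The same argument, applied to $v+\epsilon v_1-c'\underline v$, gives $v\ge c'\rho^\zeta$ on the collar. As $u(x_0)=0$ and $2\gamma<2$, the expansion yields $P_\gamma u(x_0)<0$.

Let $\lambda$ be the lowest eigenvalue of $P_\gamma$. If $\lambda>0$, Theorem A applies.

In any case $P_\gamma+T$ has a positive Green function for large $T$, so the first eigenfunction $\phi$ is positive. If $\lambda=0$, take $u=\phi$. If $\lambda<0$, small and large multiples of $\phi$ are a sub- and a supersolution of $P_\gamma u=-u^{(n+2\gamma)/(n-2\gamma)}$. Monotone iteration with $(P_\gamma+T)^{-1}$ gives a solution between them. ∎

### Theorem C

In (i), take $P=-\Delta+h$, whose Green function is positive.

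In (ii), coercivity is necessary, as one sees by testing against a positive first Robin eigenfunction. Assume coercivity. Let $Pu=\partial_\nu v+bu$, where $v$ extends $u$ and solves $-\Delta v+hv=0$. This operator is positive definite and classical, with principal symbol $|\xi|$ [LU]. Hopf's lemma gives (MP). So Theorem A gives existence.

For multiplicity we compute the first coefficient of $E$. In (i), let $V=h$ and let $\mathcal R$ be the curvature tensor. In (ii), let $V=b$ and let $\mathcal R$ be the second fundamental form. In both cases $s\ge\alpha$. Put $\omega(\mu)=\mu^\alpha$ if $s>\alpha$, and $\omega(\mu)=\mu^\alpha\log(1/\mu)$ if $s=\alpha$.

In normal coordinates at $a$, the metric has no linear term, and its quadratic term is linear in the curvature. In (ii), the symbol of order zero at $a$ is $b(a)$ plus a linear function of $\mathcal R(a)$ [LU]. The parametrix construction therefore shows:

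* The terms in (K2) of degree less than $\alpha$ vanish.
* The term of degree $\alpha$, or the logarithmic term if $s=\alpha$, is a universal linear function of $V(a)$ and $\mathcal R(a)$.
* $V$ enters through the symbol $-V(a)|\xi|^{-2\alpha}$. Its kernel is $-cV(a)|x-y|^{\alpha-s}$, or $-cV(a)\log(1/|x-y|)$ if $s=\alpha$, with $c>0$.

Also $|\varepsilon|\le C(\mu\Lambda)^{3\alpha/4}$ and $3\alpha/2<n$, so $\|\varepsilon\|_2^2=o(\omega)$. By (7) and $O(n)$-invariance,
$$E(a,\mu)=\big(A\,V(a)-B\,S(a)+o(1)\big)\,\omega(\mu),$$
uniformly in $a$. Here $S=\mathrm{Scal}$ in (i) and $S=H$ in (ii). The constants $A>0$ and $B$ depend only on $n$ and $\alpha$.

To find $B/A$, use the round sphere with $h=n(n-2)/4$, and the unit ball with $h=0$ and $b=(n-1)/2$. In both models the Green function is a multiple of $|\xi-\xi'|^{-s}$ on $S^n$. So $\mathcal E\ge1$, with equality along families concentrating at any point.

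In these models $AV-BS$ is not negative, by (8). It is not positive, by Lemma 7. Hence $B/A=\frac{n-2}{4(n-1)}$ in (i), and $B/A=\frac{n-1}2$ in (ii).

Under the hypotheses of Theorem C, it follows that $E\ge c\,\omega(\mu)$ on an open set for small $\mu$. Since $\omega(\mu)/\mu^s\to\infty$, Lemma 7 and Theorem 2 finish the proof. ∎
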